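\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\tG}{\widetilde G}

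\title[A local-global criterion for ramified groups]{A local-global criterion for torsors under ramified groups over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected linear algebraic group over a $p$-adic field $K$, and let $F$ be the function field of a curve over $K$. Colliot-Th\'el\`ene, Parimala and Suresh showed that $G$-torsors over $F$ satisfy the local-global principle for discrete valuations if $G$ is reductive with good reduction. We treat groups with bad reduction.

(i) If $G$ splits over a tamely ramified extension, the principle holds for every $F$ if and only if $R$-equivalence on $G$ is trivial over every finite extension of $K$.

(ii) Tameness is the exact range of this criterion: each wildly ramified Galois extension of $K$ gives rise to a counterexample.

There is no restriction on $p$ or on the type of $G$.
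\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $A$, residue field $k$ and uniformizer $\pi$. A \emph{function field over $K$} will be a finitely generated extension $F/K$ of transcendence degree one. Let $\Omega$ be the set of discrete valuations of $F$, and let $F_v$ be the completion at $v\in\Omega$. For a connected linear algebraic $K$-group $G$, put
$$\Sha(F,G)=\ker\Big[H^1(F,G)\to\prod_{v\in\Omega}H^1(F_v,G)\Big].$$
Colliot-Th\'el\`ene, Parimala and Suresh \cite[Thm.~4.8]{CTPS} proved that this set is trivial when $G$ comes from a reductive $A$-group. One would like to replace this hypothesis by a necessary and sufficient condition.

\medskip

{\it Question.} For which $K$-groups $G$ is $\Sha(F,G)$ trivial for every function field $F$ over $K$?

\medskip

Dividing by the unipotent radical changes neither $H^1$ nor the set of $R$-equivalence classes, so we assume throughout that $G$ is reductive. Let $L/K$ be the smallest Galois extension over which $G$ is an inner form of a split group. We call $G$ \emph{tame} if $L/K$ is tamely ramified. Since $\Gal(L/K)$ acts faithfully on a lattice whose rank is the absolute rank $r$ of $G$, every group with $r<p-1$ is tame. We prove the following results.

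\medskip

1) For tame groups we describe the obstruction (Theorem \ref{structure}):

{\it Let $G$ be tame, and let $\X/A$ be a regular projective model of $F$ whose reduced special fibre has strict normal crossings. Then $\Sha(F,G)$ is a finite abelian group, and it is a quotient of $\bigoplus_P G(K_P)/R$. Here $P$ runs through the nodes of the special fibre, and $K_P$ is an explicit finite tamely ramified extension of $K$.}

\medskip

2) For tame groups we answer the question (Theorem \ref{criterion}):

{\it Let $G$ be tame. Then $\Sha(F,G)=1$ for every function field $F$ over $K$ if and only if $G(K')/R=1$ for every finite extension $K'/K$.}

\medskip

The condition can be checked by a finite computation with a $\Gal(L/K)$-lattice. It holds when $L/K$ is unramified, and this case already contains \cite[Thm.~4.8]{CTPS}, together with all inner forms of the groups considered there. Other cases are listed in Corollary \ref{cases}.

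\medskip

3) The condition is necessary for all $G$ (Proposition \ref{tate}). Its sufficiency does not extend to any wild splitting field (Theorem \ref{wild}):

{\it Let $L/K$ be any wildly ramified finite Galois extension. There exist a reductive $K$-group $G$, inner over $L$, and a function field $F$ over $K$, such that $G(K')/R=1$ for all finite $K'/K$ and $\Sha(F,G)\neq1$.}

\medskip

We do not give a criterion for an individual wild group.

Here is the closest earlier work. The patching method of Harbater, Hartmann and Krashen \cite{HH,HHK1,HHK2} applies to rational groups, and by Krashen \cite{Kr} to retract rational groups. Under an assumption on the residue characteristic, Gille and Parimala \cite{GP2} compare patches with discrete valuations, and deduce the principle for retract rational groups over $F$. Many simply connected groups are treated in \cite{Hu,Pr,PPS}; for type $A_n$ in good characteristic, Suresh \cite{Su} describes the obstruction through $R$-equivalence. For reductive groups over the valuation ring, with general residue field, the link between $\Sha$, $R$-equivalence and the reduction graph was found in \cite{C1,C2}. The case where both the curve and the group have good reduction is studied by Bruneaux and Scavia \cite{BrS}. The groups in 2) need not be retract rational or simply connected, they need not have good reduction, and $p$ may divide the order of the Weyl group.

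The proof of 1) has two parts. In Section \ref{local} we pass from discrete valuations to patches. This step is modelled on the use of loop torsors in \cite{GP1,GP2}, but we allow roots of any order of the local parameters. In Section \ref{branches} we prove an approximation theorem which replaces rationality of the group.

\medskip

Reductive groups are connected, and discrete valuations have value group $\Z$. A discrete valuation of $F$ either is trivial on $K$ or induces a multiple of the $p$-adic valuation. We write $X_*(T)$ and $\hat T$ for the cocharacter and character lattices of a torus $T$.

\section{Reminders on reductive groups over $p$-adic fields}\label{reminders}

We fix a flasque resolution \cite[\S3]{CT}
$$1\to S\to\tG\to G\to1.$$
Thus the derived group of $\tG$ is simply connected, the quotient of $\tG$ by it is a quasitrivial torus, and $S$ is a central torus which is flasque: $H^1(K',X_*(S))=0$ for all finite $K'/K$. The construction allows us to take both tori split by $L$. We denote the boundary homomorphisms $G(\cdot)\to H^1(\cdot,S)$ by $\delta$.

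For $K'/K$ finite, $\delta$ induces an isomorphism
\begin{equation}\label{Req}
G(K')/R\simeq H^1(K',S)
\end{equation}
(Gille, Borovoi--Kunyavski\u{\i}; see \cite[\S\S8--9]{CT}). By Tate--Nakayama duality this finite group is dual to $H^1(K',\hat S)$. We shall also use the theorem of Endo and Miyata (see \cite{CTS1}): a flasque torus split by a Galois extension whose group has cyclic Sylow subgroups is a direct factor of a quasitrivial torus.

\begin{lem}\label{levi}
Let $H$ be a Levi subgroup of a minimal parabolic $K$-subgroup of $\tG$. There are a quasitrivial torus $Q$ split by $L$, fields $K\subset K_i\subset L$, central division $K_i$-algebras $D_i$ and homomorphisms $\chi_i:Q\to R_{K_i/K}\Gm$ such that
$$H\simeq\Big\{((g_i),t)\in\prod_iR_{K_i/K}\GL_1(D_i)\times Q\ :\ \Nrd(g_i)=\chi_i(t)\text{ for all }i\Big\}.$$
If $G$ is tame, it has a maximal $K$-torus split by a tamely ramified extension.
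\end{lem}

\begin{proof}
The group $H$ is inner over $L$, and $H^{\rm der}$ is simply connected and anisotropic. By Kneser's classification $H^{\rm der}=\prod R_{K_i/K}\SL_1(D_i)$ with $K_i\subset L$. Let $Q=H/H^{\rm der}$. The lattice $\hat Q$ contains the character lattice of $\tG$, and the quotient has a Galois stable basis of fundamental weights. An extension of permutation lattices splits, so $Q$ is quasitrivial.

The centre of $H$ is an extension of $Q$ by the centre $Z$ of $H^{\rm der}$. Since $H^1(K_i,\hat Q)=0$, the inclusion $Z\subset\prod R_{K_i/K}\Gm$ extends to the centre of $H$. This gives a homomorphism $H\to\prod R_{K_i/K}\GL_1(D_i)$ which is the identity on $H^{\rm der}$. It induces the $\chi_i$ and the required isomorphism. Finally, unramified maximal subfields of the $D_i$ define a maximal torus of $H$ split by an unramified extension of $L$.
\end{proof}

\section{Torsors over a two-dimensional complete local ring}\label{local}

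Let $R\supset A$ be a complete regular local ring of dimension $2$ with finite residue field $\kappa$. Let $u,v$ be regular parameters such that $\pi$ is a unit times $u^av^b$, with $a>0$ and $b\ge0$. Put $B=R[1/uv]$. Let $N_u$ and $N_v$ be the completions of the fraction field of $R$ at $(u)$ and at $(v)$.

For $n\geq1$ let $R_n=R[u_n,v_n]$, where $u_n^n=u$ and $v_n^n=v$. This is a complete regular local ring graded by $(\Z/n)^2$. The group scheme $\mu=\mu_n\times\mu_n$ therefore acts on it, and $B_n=R_n[1/uv]$ is a $\mu$-torsor over $B$. We allow $p$ to divide $n$, and fixed points are meant scheme-theoretically. A \emph{model} of a reductive $B$-group is a reductive $R_n$-group with a compatible $\mu$-action, whose restriction to $B_n$ descends to the given group. The use of such equivariant models on ramified covers is familiar from the theory of parahoric bundles \cite{BS}.

If $Y$ is a smooth $R_n$-scheme with a compatible $\mu$-action, then
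\begin{equation}\label{lift}
\text{every $\mu$-fixed point of $Y(\kappa)$ lifts to an equivariant section of $Y$.}
\end{equation}
Indeed, one lifts along the powers of the maximal ideal. Each obstruction lies in the first cohomology group of a representation of $\mu$, which vanishes because $\mu$ is diagonalizable.

\begin{lem}\label{model}
If $G$ is a tame $K$-group, then $G_B$ has a model for some $n$.
\end{lem}

\begin{proof}
Let $T\subset G$ be a maximal torus split by a tamely ramified Galois extension $L'/K$, with group $\Gamma'$, ring of integers $A'$ and ramification index $e$. Normalize the valuation of $L'$ by $\val(\pi)=1$. The pair $(G,T)$ is the twist of a split pair $(G_0,T_0)$ over $\Z$ by a cocycle
$$z_\gamma=t_\gamma n_\gamma,\qquad t_\gamma\in T_0^{\rm ad}(L'),\quad n_\gamma\in\Aut(G_0,T_0)(A').$$
The $n_\gamma$ define an action of $\Gamma'$ on $X_*(T_0^{\rm ad})$, and $\gamma\mapsto\val(t_\gamma)$ is a cocycle with values in $X_*(T_0^{\rm ad})\otimes\Q$. It is a coboundary. So there are a multiple $n$ of $e$ and a cocharacter $\nu$ with $\val(t_\gamma)=(\nu-\gamma\nu)/n$.

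Put $\varpi=u_n^av_n^b$. Write $A'=A_0[\pi']$, with $A_0/A$ unramified and $\pi'^e\in\pi A_0^\times$. The ring
$$R'=(A_0\otimes_AR_n)[\pi'/\varpi^{n/e}]\subset L'\otimes_KB_n$$
is obtained by extracting an $e$-th root of a unit. It is an \'etale Galois cover of $R_n$ with group $\Gamma'$, and it is stable under $\mu$. Change the identification of $G$ with $G_0$ over $L'\otimes_KB_n$ by $\nu(\varpi)$. The cocycle becomes
$$t_\gamma\cdot(\gamma\nu-\nu)(\varpi)\cdot n_\gamma,$$
which lies in $\Aut(G_0)(R')$ by the choice of $\nu$. As $\varpi$ is homogeneous, the action of $\mu$ becomes twisted by a homomorphism $\mu\to T_0^{\rm ad}$. Hence the action of $\Gamma'\times\mu$ extends to $G_0\times\Spec R'$. Descent along $\Gamma'$ gives the model.
\end{proof}

\begin{prop}\label{hartogs}
Let $M$ be a reductive $B$-group which has a model. An $M$-torsor $E$ over $B$ which is trivial over $N_u$ and over $N_v$ is trivial.
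\end{prop}

\begin{proof}
We use induction on the dimension of $M$. Let $\cG$ be a model. Choose points of $E$ over $N_u$ and over $N_v$. Use them to glue $E_{B_n}$ with the trivial $\cG$-torsors over the completed local rings of $R_n$ at $(u_n)$ and at $(v_n)$. This gives an equivariant $\cG$-torsor on the punctured spectrum of $R_n$. Torsors under a reductive group extend across a regular point of codimension $2$ \cite[Thm.~6.13]{CTS2}, so it extends to a torsor $\cE$ over $R_n$. The action of $\mu$ extends too, because $\cE$ is affine and its functions extend across the closed fibre.

Let $C=\Spec R_n/(u_n)=\Spec\kappa[[v_n]]$. By construction, the chosen $N_u$-point reduces to an equivariant section $s$ of $\cE$ over the generic point of $C$. Over $\bar\kappa[[v_n]]$ we may split $\cG$ and trivialize $\cE$. By the Cartan decomposition, $s$ then lies in the double coset of $\nu(v_n)$ for some cocharacter $\nu$. There are three cases.

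\smallskip

{\it $\nu$ is not central.} Let $\cG'=\Aut(\cE)$. Through $s$, the Lie algebras of $\cG^{\rm ad}_C$ and $\cG'^{\rm ad}_C$ are two graded lattices in one vector space. Consider the images of their intersection in the two closed fibres. These are graded subspaces. By the Cartan decomposition, over $\bar\kappa$ they are the Lie algebras of proper parabolic subgroups, of the opposite types defined by $\nu$ and $-\nu$.

In an adjoint group no root has zero differential, so a parabolic subgroup is the scheme-theoretic stabilizer of its Lie algebra. Our two parabolic subgroups are therefore defined over $\kappa$ and fixed by $\mu$. By \eqref{lift} they lift to equivariant parabolic subgroups $\Pi\subset\cG$ and $\Pi'\subset\cG'$.

The parabolic subgroups opposite to $\Pi$ form a torsor under its unipotent radical, and this radical has a canonical filtration with vector group quotients \cite[XXVI, \S\S2, 4]{SGA}. Since $\mu$ is diagonalizable, there is an equivariant opposite $\Pi^-$. It has the same type as $\Pi'$, so $\cE$ reduces equivariantly to $\Pi^-$. Over the affine scheme $\Spec B$, the torsor $E$ thus reduces to the proper Levi subgroup $M'\subset M$ whose model is $\Pi\cap\Pi^-$. Over any field the map $H^1(\cdot,M')\to H^1(\cdot,M)$ is injective \cite[XXVI, \S5]{SGA}. So the $M'$-torsor is trivial over $N_u$ and $N_v$, and it is trivial by induction.

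\smallskip

{\it $\nu$ is central and nonzero.} Then $\nu$ does not depend on the choices made, so it is fixed by $\Gal(\bar\kappa/\kappa)$ and by $\mu(\bar\kappa)$. The cocharacters of the radical of $\cG$ form an \'etale sheaf and $R_n$ is henselian. Hence $\nu$ defines an equivariant central subgroup $\Gm\subset\cG$. By induction applied to $M/\Gm$, the torsor $E$ comes from a $\Gm$-torsor over $B$. This is trivial because $B$ is factorial.

\smallskip

{\it $\nu$ is zero.} Then $s$ extends to an equivariant section over $C$, whose value at the closed point is $\mu$-fixed. By \eqref{lift}, $\cE$ has an equivariant section, and this descends to a section of $E$.
\end{proof}

\section{Approximation at the branches}\label{branches}

Keep the notation of Section \ref{local}, and assume that $G$ is tame. Let $F_R$ be the fraction field of $R$. Its \emph{branch fields} are $N_u$, and also $N_v$ if $b>0$.

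Let $N$ be a finite extension of a branch field. It is complete for a discrete valuation whose residue field is a local field. Composing the two valuations gives a henselian valuation $w$ on $N$, with finite residue field and value group $\Lambda\simeq\Z^2$. In this section the words \emph{unit} and \emph{unramified} refer to $w$. We call \emph{slope} the homomorphism
$$N^\times\to\Lambda/(\Lambda\cap\Q\,w(\pi))\simeq\Z,$$
which is defined up to sign. Units are norms from every unramified extension.

\begin{lem}\label{algebras}
Let $K'\subset N$ be a finite extension of $K$, let $D$ be a central simple $K'$-algebra, and let $d$ be the index of $D_N$.

{\rm(i)} The slope of a reduced norm of $D_N$ is divisible by $d$.

{\rm(ii)} $SK_1(D_N)=1$.

{\rm(iii)} Every element of slope zero in $N$ is a product of norms from finite extensions $N'/N$ such that all the algebras $D_i\otimes_KN'$ of Lemma \ref{levi} are split.
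\end{lem}

\begin{proof}
Choose $\beta\in N$ whose value generates $\Lambda\cap\Q\,w(\pi)$. The class of $D$ is $(\psi,\pi')$, with $\psi$ an unramified character and $\pi'$ a uniformizer of $K'$. Since $\pi'$ is a unit times some $\beta^j$, the class of $D_N$ is $(j\psi,\beta)$. As $w(\beta)$ is primitive in $\Lambda$, the character $j\psi$ has order $d$ over $N$, and the corresponding cyclic algebra is a division algebra. Its value group is $\Lambda+\Z\,w(\beta)/d$. This gives (i).

This division algebra is tame and semiramified. Its $SK_1$ is therefore a quotient of the Tate cohomology group $\hat H^{-1}$ of the multiplicative group of its residue extension \cite[\S\S3--4]{HW}. That extension is cyclic, so Hilbert's theorem 90 gives (ii).

Let $m$ be a multiple of all $[K_i:K]\deg D_i$. The description of Brauer classes above shows that both $N(\beta^{1/m})$ and the unramified extension of degree $m$ split the $D_i$. Their norms include $\pm\beta$ and all units. This gives (iii).
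\end{proof}

Let $K^t$ be the maximal tamely ramified extension of $K$. Write $\pi=\zeta\beta^{e p^j}\epsilon$, where $\beta$ is as above, $e$ is prime to $p$, $\zeta$ is a root of unity of order prime to $p$, and $\epsilon$ is a principal unit. Then $\pi/\zeta$ is an $e$-th power in $N$. Consequently
\begin{equation}\label{constants}
\begin{gathered}
N\cap K^t\text{ has the same residue field as }N,\text{ and}\\
\text{its value group has $p$-power index in }\Lambda\cap\Q\,w(\pi).
\end{gathered}
\end{equation}
For a branch field we can be explicit. Write $\pi=\zeta u^av^b\epsilon$, with $\zeta$ as before and $\epsilon\in R$ congruent to $1$ modulo $(u,v)$. Let $K_\kappa/K$ be the unramified extension with residue field $\kappa$, and let $e$ be the prime-to-$p$ part of $\gcd(a,b)$. Then for each branch field $N$, the field $N\cap K^t$ is
\begin{equation}\label{KR}
K_R:=K_\kappa\big((\pi/\zeta)^{1/e}\big)\subset F_R.
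\end{equation}

\begin{lem}\label{flasque}
Let $N$ be a branch field.

{\rm(i)} An element of slope $1$ in $N$ has slope $\pm1$ in every field between $N$ and $LN$.

{\rm(ii)} The map $H^1(K_R,S)\to H^1(N,S)$ is onto. Hence $\delta:G(K_R)\to H^1(N,S)$ is onto.
\end{lem}

\begin{proof}
The field $LN$ lies in an extension obtained from an unramified one by adjoining a root of $\pi$ of order prime to $p$. So its value group lies in $\Lambda+\Q\,w(\pi)$, which proves (i).

The fields $N$ and $K^t$ are linearly disjoint over $K_R$. Thus $\Delta=\Gal(LN/N)$ equals $\Gal(LK_R/K_R)$, and $LN\cap K^t=LK_R$. We have
$$H^1(N,S)=H^1(\Delta,X_*(S)\otimes(LN)^\times).$$
Since $L/K$ is tame, the Sylow $p$-subgroups of $\Delta$ are cyclic. By the theorem of Endo and Miyata, $H^1(N,S)$ has no $p$-torsion.

Let $V\subset(LN)^\times$ be the subgroup of elements of slope zero. The quotient is $\Z$ with trivial action, and $H^1(\Delta,X_*(S))=0$. So $H^1(\Delta,X_*(S)\otimes V)$ maps onto $H^1(N,S)$. Principal units are uniquely $\ell$-divisible for each prime $\ell\ne p$. By \eqref{constants} applied to $LN$, the same is true of $V/(LK_R)^\times$. Hence $H^1(K_R,S)\to H^1(N,S)$ is onto on $\ell$-primary parts for all $\ell\neq p$. The last assertion follows from \eqref{Req}.
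\end{proof}

\begin{prop}\label{density}
The group $\tG(F_R)$ is dense in $\prod_N\tG(N)$, where $N$ runs through the branch fields, each with the topology of its discrete valuation.
\end{prop}

\begin{proof}
A dense open subset of $\tG$ is the product of an affine space and the group $H$ of Lemma \ref{levi}, so it suffices to treat $H$. For a field $E\supset K$, let $Q(E)^\natural$ be the image of $H(E)$ in $Q(E)$. It consists of the $t$ for which each $\chi_i(t)$ is a reduced norm. By the norm principle for reduced norms, $\Norm_{E'/E}$ maps $Q(E')^\natural$ into $Q(E)^\natural$ for $E'/E$ finite.

The groups $R_{K_i/K}\GL_1(D_i)$ satisfy weak approximation. By Lemma \ref{algebras}(ii), the closure of $H(F_R)$ therefore contains $\prod_NH^{\rm der}(N)$. Since $H\to Q$ is smooth, it remains to prove that $Q(F_R)^\natural$ is dense in $\prod_NQ(N)^\natural$.

Let $y$ be a cocharacter of $Q$ defined over $E$. On each field factor $E_\iota$ of $K_i\otimes_KE$, the map $\chi_i\circ y$ is given by an exponent $m_\iota$. Call $y$ \emph{admissible} if the index of $D_i\otimes_{K_i}E_\iota$ divides $m_\iota$ for all $i$ and $\iota$. In that case $y(E^\times)\subset Q(E)^\natural$. Fix a branch field $N$.

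\smallskip

{\it Claim: $Q(N)^\natural$ is generated by the elements $\Norm_{N'/N}(y(c))$, where $N'/N$ is finite, $y$ is admissible over $N'$, and $c\in N'^\times$.}

\smallskip

Let $t\in Q(N)^\natural\subset X_*(Q)\otimes(LN)^\times$, and let $z\in N$ have slope $1$. Taking slopes and using Lemma \ref{flasque}(i), we find a cocharacter $y$ over $N$ such that $t=y(z)t_0$, where all coordinates of $t_0$ have slope zero. Here the coordinates refer to a decomposition $Q_N=\prod_\alpha R_{N_\alpha/N}\Gm$. Apply Lemma \ref{algebras}(iii) to each $N_\alpha$. It shows that $t_0$ is a product of elements of the stated form, because every cocharacter is admissible over a field which splits the $D_i$. In particular $y(z)\in Q(N)^\natural$. By Lemmas \ref{algebras}(i) and \ref{flasque}(i), $y$ is admissible. This proves the claim.

Consider one such generator. By Krasner's lemma, the algebraic closure of $F_R$ in $N'$ is dense in $N'$. It is henselian, so it has the same Galois group as $N'$, and algebras over it keep their index over $N'$. Hence $N'$ is a completion of a finite extension $E/F_R$ over which $y$ is defined and admissible. Choose $c'\in E^\times$ close to $c$ in $N'$, and close to $1$ at all other places of $E$ above the branches. Then $\Norm_{E/F_R}(y(c'))$ lies in $Q(F_R)^\natural$. It is close to the given generator in $Q(N)$, and close to $1$ at the other branch if there is one.
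\end{proof}

\section{The obstruction to the local-global principle for tame groups}

Let $F$ be a function field over $K$. Let $\X/A$ be a regular projective model whose reduced special fibre $Y$ has strict normal crossings. For $P\in Y$, let $F_P$ be the fraction field of the completed local ring of $\X$ at $P$. If $P$ is closed, this ring is of the type considered in Section \ref{local}, with $u,v\in\mathcal O_{\X,P}$, and we write $K_P\subset F_P$ for the field \eqref{KR}.

We recall the results on patching that we need. Let $\cP\subset Y$ be the inverse image of the closed point at infinity under a finite morphism $\X\to\mathbb P^1_A$, and assume that $\cP$ contains the nodes of $Y$. Such sets are cofinal among finite sets of closed points \cite[Prop.~6.6]{HH}. Let $\cU$ be the set of components of $Y\setminus\cP$, and let $\cB$ be the set of branches of $Y$ at the points of $\cP$. For $U\in\cU$, let $F_U$ be the fraction field of the $\pi$-adic completion of the ring of functions regular along $U$. If $\wp\in\cB$ is a branch at $P$ along $U$, the branch field $F_\wp$ contains $F_P$ and $F_U$. For a reductive $F$-group $M$, put
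$$M_\cP=\prod_{P\in\cP}M(F_P),\qquad M_\cU=\prod_{U\in\cU}M(F_U),\qquad M_\cB=\prod_{\wp\in\cB}M(F_\wp).$$
Let $\Sha_\cP(F,M)\subset H^1(F,M)$ be the set of classes which are trivial over all these fields.

\begin{itemize}
\item[(P1)] Gluing trivial torsors gives a bijection $M_\cP\backslash M_\cB/M_\cU\simeq\Sha_\cP(F,M)$ \cite[Cor.~3.6]{HHK2}.
\item[(P2)] The union of the $\Sha_\cP(F,M)$ is the set of classes which are trivial over $F_P$ for all $P\in Y$, and it is contained in $\Sha(F,M)$ \cite[Cor.~5.9, Prop.~8.2]{HHK2}.
\item[(P3)] The product $M_\cP M_\cU$ contains a neighbourhood of $1$ in $M_\cB$. This is \cite[Prop.~3.7(1)]{GP1}, applied to the Weil restriction of $M$ along $\X\to\mathbb P^1_A$.
\end{itemize}

\begin{thm}\label{structure}
Let $G$ be a tame $K$-group, and let $F$, $\X$ and $\cP$ be as above.

{\rm(i)} A class in $H^1(F,G)$ lies in $\Sha(F,G)$ as soon as it is trivial over the completions at the codimension $1$ points of $\X$.

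{\rm(ii)} There is a bijection of pointed sets
$$\Sha(F,G)\simeq\operatorname{coker}\Big[\delta:G_\cP\times G_\cU\to\bigoplus_{\wp\in\cB}H^1(F_\wp,S)\Big].$$

{\rm(iii)} This abelian group is a quotient of the finite group $\bigoplus_PG(K_P)/R$, where $P$ runs through the nodes of $Y$.
\end{thm}

\begin{proof}
Let $E$ be a $G$-torsor over $F$ which is trivial over the completions at the codimension $1$ points of $\X$. Gluing with trivial torsors at finitely many closed points extends $E$ to the generic fibre of $\X$. Let $P\in Y$ be closed. The fields $N_u$ and $N_v$ attached to $P$ contain completions of $F$ at codimension $1$ points of $\X$. By Lemma \ref{model} and Proposition \ref{hartogs}, $E$ is trivial over $F_P$. By (P2), this proves (i) and shows that $\Sha(F,G)$ is the union of the sets $\Sha_\cP(F,G)$.

Now fix $\cP$, and let $g\in G_\cB$. Let $M$ be the automorphism group of the torsor defined by $g$. We may identify $M_\cP\subset M_\cB$ with $G_\cP\subset G_\cB$, and then $M_\cU=gG_\cU g^{-1}$. By (P3) for $M$, the double coset $G_\cP\,g\,G_\cU$ contains a neighbourhood of $g$. So all double cosets are open, hence closed, and they are stable under left multiplication by the closure of $G_\cP$. By Proposition \ref{density}, this closure contains the image of $\tG_\cB$. That image is the kernel of
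$$\delta:G_\cB\to\bigoplus_\wp H^1(F_\wp,S),$$
and this map is onto by Lemma \ref{flasque}(ii). Thus (P1) identifies $\Sha_\cP(F,G)$ with the cokernel in (ii).

Select one branch at each node. By Lemma \ref{flasque}(ii), an element of $\bigoplus_\wp H^1(F_\wp,S)$ can be modified by an element of $\prod_{P\in\cP}G(K_P)\subset G_\cP$ so that it vanishes outside the selected branches. Its remaining components again come from the groups $G(K_P)/R$. So the cokernel is a quotient of the group in (iii).

In other words, every torsor in $\Sha_\cP(F,G)$ is obtained by gluing with elements of $G(K_P)$ at the selected branches and with $1$ elsewhere. Such a torsor does not change when $\cP$ is enlarged. Therefore all the sets $\Sha_\cP(F,G)$ coincide, and they equal $\Sha(F,G)$.
\end{proof}

\begin{remark}
If $F$ has a smooth model, there are no nodes, and $\Sha(F,G)=1$ for every tame $G$.
\end{remark}

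\section{Tate curves and the criterion}

For groups with good reduction, it is shown in \cite{C1,C2} that a loop in the reduction graph turns $R$-equivalence classes over the residue field into locally trivial torsors. The following analogue uses classes over $K$ and needs no hypothesis on the reduction of $G$.

\begin{prop}\label{tate}
Let $G$ be any reductive $K$-group, and let $F$ be the function field of a Tate curve over $K$. If $G(K)/R\neq1$, then $\Sha(F,G)\neq1$.
\end{prop}

\begin{proof}
Write the curve as $X^{\rm an}=\Gm^{\rm an}/q^\Z$, as a Berkovich space. For $g\in G(K)$, let $E_g$ be the quotient of $\Gm^{\rm an}\times G^{\rm an}$ by $(x,h)\mapsto(qx,gh)$. By GAGA this is an algebraic $G$-torsor over $X$. It is locally trivial for the topology of $X^{\rm an}$, so it has a point over the completed residue field of every point of $X^{\rm an}$. If $v\in\Omega$ is nontrivial on $K$, then $F_v$ is such a field. If $v$ is trivial on $K$, then the residue field of $v$ is such a field, and Hensel's lemma applies. Thus $E_g$ defines a class in $\Sha(F,G)$. Assume that this class is trivial. By \eqref{Req}, it suffices to show that $\delta(g)=0$.

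Choose an exact sequence of tori
$$1\to S\to Q'\xrightarrow{\ \rho\ }T\to1$$
with $Q'$ quasitrivial, and put $G'=(\tG\times Q')/S$. The group $G'$ maps to $T$, and it maps onto $G$ with kernel $Q'$. Lift $g$ to $g'\in G'(K)$, and let $t\in T(K)$ be the image of $g'$. The classes of $g$ and $t$ in $H^1(K,S)$ agree up to sign. By Hilbert's theorem 90, $E_{g'}$ is trivial over $F$, hence so is $E_t$. There is thus a meromorphic map $f$ from $\Gm^{\rm an}$ to $T$ with $f(qx)=t\,f(x)$.

The divisor of $f$ descends to $X$. It is supported at finitely many closed points, with residue fields $K_j$, and its coefficients are cocharacters of $T$ defined over $K_j$. Since $S$ is flasque, these lift to cocharacters $y_j$ of $Q'$ over $K_j$. Represent the points by $a_j\in K_j^\times$. The theta function
$$\theta(x)=\prod_{m\ge0}(1-q^mx)\prod_{m\ge1}(1-q^m/x)$$
has simple zeros along $q^\Z$ and satisfies $\theta(qx)=-x^{-1}\theta(x)$. Put
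$$h(x)=\prod_j\Norm_{K_j/K}\big(y_j(\theta(x/a_j))\big).$$
Then $f/\rho(h)$ has neither zeros nor poles, so it is the product of a constant and a cocharacter of $T$ over $K$. Multiplying $h$ by a lift of this cocharacter, we may assume that $f/\rho(h)$ is constant. We have $h(qx)=c\,\eta(x)\,h(x)$, with $c\in Q'(K)$ and $\eta$ a cocharacter. Hence $t=\rho(c\,\eta(x))$ for all $x$. Taking $x=1$ gives $t=\rho(c)$, so $\delta(g)=0$.
\end{proof}

\begin{thm}\label{criterion}
For a tame $K$-group $G$, the following conditions are equivalent.

{\rm(i)} $\Sha(F,G)=1$ for every function field $F$ over $K$.

{\rm(ii)} $G(K')/R=1$ for every finite extension $K'/K$.

{\rm(iii)} $H^1(\Delta,\hat S)=0$ for every subgroup $\Delta$ of $\Gal(L/K)$.
\end{thm}

\begin{proof}
Proposition \ref{tate}, applied over each $K'$, shows that (i) implies (ii). Theorem \ref{structure}(iii) gives the converse. Conditions (ii) and (iii) are equivalent by \eqref{Req} and Tate--Nakayama duality.
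\end{proof}

\begin{cor}\label{cases}
We have $\Sha(F,G)=1$ for every function field $F$ over $K$ in each of the following cases.

{\rm(a)} $G$ is an inner form of a group with good reduction.

{\rm(b)} $L/K$ is totally and tamely ramified.

{\rm(c)} $G$ is tame and absolutely almost simple, of any isogeny type.

{\rm(d)} $G$ is tame, $G^{\rm der}$ is simply connected and $G/G^{\rm der}$ is quasitrivial.
\end{cor}

\begin{proof}
In (a) and (b) the group $\Gal(L/K)$ is cyclic, and in (c) it is a subgroup of the symmetric group on three letters. Condition (iii) then follows from the theorem of Endo and Miyata. In (d) one may take $S=1$.
\end{proof}

\begin{remark}
Condition (ii) is weaker than retract rationality. For instance, if the index of $D$ is divisible by $4$, the group $\SL_1(D)$ falls under (a) but is not retract rational \cite{Me}. On the other hand, the condition can fail for tame groups. For $p$ odd, the norm one torus $T$ of the biquadratic extension of $K$ has $T(K)/R=\Z/2$ \cite{CTS1}.
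\end{remark}

\section{Why tameness cannot be dropped}

We now show by an explicit computation that Corollary \ref{cases}(d), and with it Theorem \ref{criterion}, fails for every wild splitting field.

\begin{thm}\label{wild}
Let $L/K$ be a wildly ramified finite Galois extension. There is a reductive $K$-group $G$, inner over $L$, with $G^{\rm der}$ simply connected and $G/G^{\rm der}$ quasitrivial, such that $\Sha(F,G)\neq1$ for some function field $F$ over $K$. This group satisfies $G(K')/R=1$ for every finite extension $K'/K$.
\end{thm}

\begin{proof}
The last assertion follows from \eqref{Req}, with $S=1$. Let $\tau$ be an element of order $p$ of the inertia group, and let $K_0$ be its fixed field. If $G_0$ and $F$ give an example over $K_0$, then $R_{K_0/K}G_0$ and $F$ give one over $K$, because $(G_0)_F$ is a direct factor of $(R_{K_0/K}G_0)_F$. We may thus assume that $L/K$ is cyclic and totally ramified of degree $p$, with group $\langle\tau\rangle$.

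\smallskip

{\it The group and the curve.} Let $D$ be a central division $L$-algebra of degree $p$. Define
$$G=\{(g,t)\in R_{L/K}(\GL_1(D)\times\Gm)\ :\ \Nrd(g)\,\tau(t)/t=1\}.$$
This is an extension of $R_{L/K}\Gm$ by $R_{L/K}\SL_1(D)$.

Let $\varpi$ be a uniformizer of $L$, and let $f\in A[y]$ be its minimal polynomial. Since the ramification is wild, $\epsilon=\varpi-\tau\varpi$ satisfies $|\epsilon|<|\varpi|$. Choose $c\in A^\times$ such that $z^p-z-c$ is irreducible over $k$, and take $\pi=f(0)/c$ as uniformizer of $K$. Let $F$ be the extension of $K(z)$ defined by
\begin{equation}\label{curve}
f(y)=\prod_{j=0}^{p-1}(y-\tau^j\varpi)=\pi(z^p-z).
\end{equation}
This is an Eisenstein equation for the Gauss valuation, so the extension of that valuation to $F$ has residue field $k(z)$. The residue of $y^p/\pi$ is $z^p-z-c$, which is not a $p$-th power. Hence $L$ does not embed in $F$, and $LF=L\otimes_KF$ is a field. Let $X$ be the smooth projective curve with function field $F$.

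Every closed point of $X$ has degree divisible by $p$. Otherwise \eqref{curve} would have a solution $(y,z)$ in an extension $K'/K$ of degree prime to $p$. Let $\val$ be the normalized valuation of $K'$; then $e=\val(\pi)$ is prime to $p$. If $\val(y)>e/p$, then $z$ reduces to a root of $z^p-z-c$, which is impossible. If $\val(y)<e/p$, then $\val(z)<0$ and $p\val(y)=e+p\val(z)$, which is also impossible.

Put
$$h=1-\frac{z^p-z}{c},\qquad\varphi=\frac{1-z^{p-1}}{h},\qquad a=1+\frac{\varphi\,\epsilon}{y-\varpi}\in(LF)^\times.$$
Let $E$ be the $G$-torsor over $F$ given by $\Nrd(g)\,\tau(t)/t=a$.

\smallskip

{\it $E$ has a point over each $F_v$.} If $v$ is trivial on $K$, compose it with the $p$-adic valuation of its residue field. In all cases we get a henselian valuation $|\cdot|$ on $F_v$ extending that of $K$. We extend it to each factor of $L\otimes_KF_v$. Since $D$ is split by an unramified extension, principal units of these factors are reduced norms.

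If $|z|\le1$, every factor in \eqref{curve} has absolute value at most $|\varpi|$, and so
\begin{equation}\label{estimate}
|y-\tau^j\varpi|\ge|\varpi|\,|z^p-z|\qquad\text{for all }j.
\end{equation}
We distinguish four cases.

(1) If $|z|<1$, then $|1-\varphi|\le|z|=|z^p-z|$. With $t_0=y-\varpi$ we have
$$a=\frac{\tau(t_0)}{t_0}\Big(1-\frac{(1-\varphi)\,\epsilon}{y-\tau\varpi}\Big),$$
and by \eqref{estimate} the second factor is a principal unit.

(2) If $|z|=|h|=1$, then $|\varphi|=|z^p-z|$, and by \eqref{estimate} $a$ is a principal unit.

(3) If $|z|>1$, then $|\varphi|<1$ and $|y-\varpi|>|\varpi|$, so $a$ is a principal unit.

(4) If $|z|=1$ and $|h|<1$, the residue field contains a root of $z^p-z-c$. Then $F_v$ contains the unramified extension of $K$ of degree $p$, and $D\otimes_KF_v$ is split.

In each case $E(F_v)\neq\emptyset$.

\smallskip

{\it $E$ has no point over $F$.} Let $\Sigma$ be the set of closed points of $X_L$ whose degree over $L$ is prime to $p$. The group $\langle\tau\rangle$ acts freely on $\Sigma$, since a fixed point would lie over a closed point of $X$ of degree prime to $p$. For $t\in(LF)^\times$, let $\dv_\Sigma(t)$ be the part of its divisor supported on $\Sigma$, with coefficients taken modulo $p$. Principal divisors have degree zero, so $\dv_\Sigma(t)$ has degree $0$ in $\Z/p$.

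Case (4) cannot occur at a point of $\Sigma$. In cases (2) and (3) the function $a$ has order zero. In the region $|z|<1$ the function $t_0$ has no pole, and it has a single, simple zero, at the $L$-point $x_0=(\varpi,0)$. By case (1) we get
$$\dv_\Sigma(a)=\tau x_0-x_0.$$

Suppose that $a=\Nrd(g)\,\tau(t)/t$ with $g\in(D\otimes_KF)^\times$ and $t\in(LF)^\times$. The algebra $D$ remains a division algebra over the residue field of each point of $\Sigma$, so $\dv_\Sigma(\Nrd g)=0$. It follows that $\dv_\Sigma(t)-x_0$ is invariant under $\tau$. Since the action on $\Sigma$ is free, an invariant divisor has degree $0$ in $\Z/p$. But $\dv_\Sigma(t)-x_0$ has degree $-1$. This contradiction shows that $E(F)=\emptyset$.
\end{proof}

\end{document}
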